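# $L^p$-boundedness of the wave operators for magnetic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-i\nabla-A)^2+V$ on $\mathbb R^n$, $n\ge3$, where $A$ and $V$ are symbols of orders $-1-\delta$ and $-2-\delta$. We determine the exponents $1<p<\infty$ for which the wave operators are bounded on $L^p$, with no smallness assumption and no assumption at zero energy. If zero is regular, they are bounded for all $1<p<\infty$. If the magnetic field is nonzero, they are unbounded on $L^1$ and $L^\infty$.

## 1. Introduction

Let $n\ge3$, $D=-i\nabla$, $H_0=-\Delta$ and $H=(D-A)^2+V$. Write $u\in S^m$ if $|\partial^\alpha u|\le C_\alpha\langle x\rangle^{m-|\alpha|}$ for all $\alpha$. We assume that $A$ and $V$ are real and that
$$A\in S^{-1-\delta},\qquad V\in S^{-2-\delta}\qquad\text{for some }0<\delta<1. \tag{1}$$
The value $\delta=0$ would be scaling-critical. The wave operators are $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$. "Bounded on $L^p$" means bounded in the $L^p$ norm on $L^2\cap L^p$.

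### Previous results

For $A=0$, Yajima [Y1] proved boundedness for $1\le p\le\infty$ when zero is regular. For $n=3$, almost critical decay suffices; see Beceanu–Schlag [BS]. The sharp ranges in the presence of zero eigenvalues or resonances are due to Goldberg–Green [GG], Yajima [Y2, Y3] and Cheng–Miao–Yao [CMY]. For large potentials and $n\ge4$, the decay assumed grows with $n$. For example, [CMY] requires $|V|\lesssim\langle x\rangle^{-n-4-\varepsilon}$.

For $A\ne0$, $L^p$ bounds are known for exactly homogeneous models of Aharonov–Bohm type in the plane, where variables separate. See Fanelli–Su–Wang–Zhang–Zheng [FSWZZ] and D'Ancona–Gao–Zhang [DGZ]. For short-range $A$, Erdoğan–Goldberg–Schlag [EGS] proved Strichartz and smoothing estimates, and Beceanu–Kwon [BK] proved $L^1\to L^\infty$ decay for $n=3$.

To my knowledge, no $L^p$ bound for $W_\pm$ with $p\neq2$ was known for a short-range magnetic potential with nonzero field, even for small $A\in C_c^\infty(\mathbb R^3)$. The difficulty is that a first-order perturbation does not become small at high energy.

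### The result

Let $\mathcal N=\{\phi\in\dot H^1(\mathbb R^n):H\phi=0\}$ be the space of zero-energy eigenfunctions and resonances. By Lemma 1 below, each $\phi\in\mathcal N$ satisfies
$$\phi=c(\phi)|x|^{2-n}+O(|x|^{2-n-\delta}).$$
If $c(\phi)=0$, then
$$\phi=d(\phi)\cdot x\,|x|^{-n}+O(|x|^{1-n-\delta}).$$
Define
$$\kappa=\begin{cases}\min(2,n-2)&\text{if }c\not\equiv0\text{ on }\mathcal N,\\ 1&\text{if }c\equiv0\text{ and }d\not\equiv0,\\ 0&\text{otherwise, in particular if }\mathcal N=\{0\}.\end{cases}$$

**Theorem.** Assume (1).

**(a)** For $1<p<\infty$, $W_\pm$ is bounded on $L^p(\mathbb R^n)$ if and only if $p<n/\kappa$ or $p=2$. Here $n/0=\infty$.

**(b)** If $dA\not\equiv0$, then $W_\pm$ is unbounded on $L^1$ and on $L^\infty$.

For a nonzero field this decides every $p\in[1,\infty]$. For $n\ge4$, the decay rate in (a) appears to be new even when $A=0$, although we assume more smoothness than the papers above. We do not treat $n=2$, or the endpoints when $dA\equiv 0$.

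The identities $f(H)P_{ac}=W_\pm f(H_0)W_\pm^*$ and $f(H_0)=W_\pm^*f(H)W_\pm$ give the following.

**Corollary.** If $\kappa=0$ and $1<p,q<\infty$, then
$$\|f(H)P_{ac}\|_{p\to q}\approx\|f(H_0)\|_{p\to q}$$
uniformly over bounded Borel functions $f$. In particular,
$$\|e^{-itH}P_{ac}\|_{p'\to p}\lesssim|t|^{-n(1/2-1/p)},\qquad 2\le p<\infty,\ n\ge3.$$

### Method

We build on the scheme used by Cheng, Soffer, Wu and Yao [CSWY] for $(-\Delta)^m+V$, which has three parts.

1. Split the kernel according to the relative size of $|x|$ and $|y|$, and reduce the region $|x|\sim|y|$ to a radial Hilbert transform.
2. Invert the Birman–Schwinger operator at zero energy by rescaling its blocks until an invertible leading matrix appears.
3. Derive unboundedness from slow local decay, an argument that also appears in [Y3].

These are used in §3, §6 and §7 respectively. Three further ingredients handle first-order terms and slow decay.

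- The region $|x|\sim|y|$ is refined into unit shells. On each shell, a derivative of the first Born term is a Calderón–Zygmund operator (§3).
- Symbol estimates for generalized eigenfunctions follow from covariance under translations, rotations and dilations (§4), in the spirit of Beals' commutator criterion [Be].
- The wave operator is factored into an infinite product over spatial scales (§5).

## 2. Preliminaries

Complex conjugation turns $W_+$ for $(A,V)$ into $W_-$ for $(-A,V)$ and preserves $\kappa$. So we treat only $W=W_-$.

We write $\langle f,u\rangle=\int f\bar u$, $\hat f(\xi)=\int e^{-ix\xi}f$ and $R_0(z)=(H_0-z)^{-1}$. Let $B_r=\{|x|<r\}$ and $B=B_1$. Fix a radial $\theta\in C_c^\infty(B)$ with $0\le\theta\le1$ and $\theta=1$ on $B_{1/2}$. The space $\mathcal D=\{f:\hat f\in C_c^\infty(\mathbb R^n\setminus0)\}$ is dense in $L^2\cap L^p$ for $1<p<\infty$.

Call $L=b\cdot D+D\cdot b+q$ *admissible* if $b\in S^{-1-\delta}$ and $q\in S^{-2-\delta}$ are real. Thus $H=H_0+L$ with $b=-A$ and $q=|A|^2+V$. Let $W_L$ be the wave operator $W_-$ of $H_0+L$, and put
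$$\|L\|_N=\max_{|\alpha|\le N}\sup_x\big(\langle x\rangle^{1+\delta+|\alpha|}|\partial^\alpha b|+\langle x\rangle^{2+\delta+|\alpha|}|\partial^\alpha q|\big).$$
Set $\sigma=(1+\delta)/2$ and $Z=\langle x\rangle^{-\sigma}|D|^{1/2}$. We use the following known facts for admissible $L$.

**(K1)** $W_L$ exists and is complete. The operator $H_0+L$ has no singular continuous spectrum and no positive eigenvalues ([Ag], [Hö, Ch. 14], [KT]).

**(K2)** The operator $Q(E)=ZR_0(E+i0)Z^*$ is bounded on $L^2$ uniformly in $E>0$, and
$$\int_{\mathbb R}\|Ze^{itH_0}f\|_2^2\,dt+\int_0^\infty\|ZR_0(E\pm i0)f\|_2^2\,dE\lesssim\|f\|_2^2 .$$
For each $E_0>0$, the boundary value $Z(H_0+L-E-i0)^{-1}Z^*$ exists and is bounded uniformly in $E\ge E_0$. This requires no hypothesis at zero energy ([EGS, Theorem 1.2 and §2]).

Call $L$ *small* if $\|L\|_1\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(n,\delta)>0$ is sufficiently small. Hardy's inequality then gives $\frac12H_0\le H_0+L\le2H_0$. So there are no eigenvalues, and $W_L$ is unitary.

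**Lemma 1.** Each $\phi\in\mathcal N$ lies in $S^{2-n}$ and has the expansions stated in §1. The coefficient $c(\phi)$ is a fixed nonzero multiple of $\int L\phi$. If $c(\phi)=0$, then $\phi\in S^{1-n}$. If also $d(\phi)=0$, then $\phi\in S^{\varepsilon-n}$ for all $\varepsilon>0$.

*Proof.* Apply rescaled interior elliptic estimates on the balls of radius $\langle x\rangle/2$ about $x$. Since $\phi\in L^{2n/(n-2)}$, they give $\phi\in S^{-(n-2)/2}$. They also show that $\phi=O(\langle x\rangle^{-s})$ implies $\phi\in S^{-s}$, and hence $L\phi=O(\langle x\rangle^{-s-2-\delta})$. By Liouville's theorem, $\phi=-(-\Delta)^{-1}L\phi$.

Let $t>0$ be a non-integer and $f=O(\langle x\rangle^{-t-2})$. Expand $|x-y|^{2-n}$ by Taylor's formula on $|y|<|x|/2$. This shows that the Newton potential of $f$ is the sum of its multipole terms of degree $2-n-\ell$ with $n-2+\ell<t$, plus $O(|x|^{-t})$.

So the decay of $\phi$ improves by almost $\delta$ at each step, until a nonzero multipole term appears. Taking $t=n-2+\delta$, and then $t=n-1+\delta$ if $c(\phi)=0$, gives the two expansions. ∎

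**Lemma 2.** Let $b,q$ be complex functions with $|b|\le\langle x\rangle^{-1-\delta}$ and $|\nabla b|+|q|\le\langle x\rangle^{-2-\delta}$. Then
$$|\langle bD_jf,u\rangle|+|\langle qf,u\rangle|\lesssim\|Zf\|_2\|Zu\|_2 .$$
Hence $L=Z^*\Lambda_LZ$, where $\Lambda_L$ is linear in $L$ and $\|\Lambda_L\|_{2\to2}\lesssim\|L\|_1$.

*Proof.* Let $L^2_s=\langle x\rangle^{-s}L^2$. The Riesz transforms and $|D|^{it}$ are bounded on $L^2_s$ for $|s|<n/2$, with polynomial growth in $t$. Schur's test with $\langle x\rangle^{-n/2}$ gives $|D|^{-r}:L^2_{s+r}\to L^2_s$ when $-n/2<s<s+r<n/2$. Since $\sigma+\frac12<n/2$, the case $r=\frac12$ handles $q$.

For $b$, consider the analytic family
$$\langle x\rangle^{\sigma+1/2-z}|D|^{-z}\,bD_j\,|D|^{z-1}\langle x\rangle^{\sigma-1/2+z}.$$
The facts above show that it is bounded on $L^2$ for $\operatorname{Re}z=0$. After writing $bD_j=D_jb-(D_jb)$, they show the same for $\operatorname{Re}z=1$. Stein interpolation at $z=\frac12$ finishes the proof. ∎

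## 3. The first Born term gains a derivative

For $h\in C_c^\infty(B_2)$, define $\mathcal B_h$ by
$$\langle\mathcal B_hf,u\rangle=\int_0^\infty\langle he^{itH_0}f,e^{itH_0}u\rangle\,dt.$$
By Lemma 2 and (K2), $\mathcal B_h$ and $\mathcal B_hD_j$ are bounded on $L^2$, with norms $\lesssim\|h\|_{C^1}$. Put $w_\nu(\xi)=|\xi|^{-\nu}\langle\xi\rangle^{1+\nu}$.

**Proposition 3.** There is $N_0=N_0(n)$ such that, for $0\le\nu\le n-2$ and $1<p<n/\nu$,
$$\|\mathcal B_h\,w_\nu(D)f\|_p\lesssim\|h\|_{C^{N_0}}\|f\|_p,\qquad f\in\mathcal D.$$

*Proof.* Normalize $\|h\|_{C^{N_0}}=1$, with $N_0$ large.

**Step 1: the kernel.** Insert the kernel of the free propagator and substitute $s=1/(2t)$. The kernel of $\mathcal B_h$ is $k(\Phi(x)-\Phi(y))$, where
$$\Phi(x)=\big(x,\tfrac12|x|^2\big),\qquad k(v,\tau)=\frac1{2(2\pi)^n}\int_0^\infty s^{n-2}e^{is\tau}\hat h(sv)\,ds .$$
This is a form of Yajima's formula [Y1]. Truncations of the integral are $O(|v|^{1-n})$, which justifies the computation.

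We claim that
$$|\partial^\alpha k(v,\tau)|\lesssim(|v|+|\tau|)^{1-n-|\alpha|},\qquad|\alpha|\le2,\ v\neq0. \tag{2}$$
Each derivative has the form $\int_0^\infty s^me^{is\tau}g(sv)\,ds$, where $m=n-2+|\alpha|$ and $g$ is a constant times a derivative of $\hat h$. This is $O(|v|^{-m-1})$. It is also $O(|\tau|^{-m-1})$ after $m+1$ integrations by parts, because $\int_0^\infty|\partial_s^{m+1}(s^mg(sv))|\,ds\lesssim1$ by scaling. This proves (2).

Let $\varrho(x,y)=|\Phi(x)-\Phi(y)|$ and $R=\langle x\rangle$. If $\varrho(x,y)\le t$, then $|x-y|\le t$ and $||x|^2-|y|^2|\le2t$. Hence
$$|\{y:\varrho(x,y)\le t\}|\lesssim\begin{cases}t^n/R,&t\le R,\\ tR^{n-2},&R\le t\le R^2,\\ t^{n/2},&t\ge R^2.\end{cases}$$
Summing over dyadic $t$ and using $n\ge3$ gives
$$\sup_x\int\varrho(x,y)^{1-n}\,dy<\infty. \tag{3}$$
By Schur's test, $\mathcal B_h$ is bounded on every $L^p$.

**Step 2: $T=\mathcal B_hD_j$ is bounded for $1<p<\infty$.** Off the diagonal, the kernel of $T$ is
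$$-i(\partial_{v_j}k+y_j\partial_\tau k)(\Phi(x)-\Phi(y))=O(\langle y\rangle\varrho^{-n}).$$
Take $\zeta\in C_c^\infty((-3,3))$ equal to $1$ on $[-2,2]$. For integers $m\ge0$, let $\zeta_m(x)=\zeta(|x|-m)$, and let $1_m$ be the indicator of $\{m\le|x|<m+1\}$. Then
$$T=\sum_m(1-\zeta_m)T1_m+\sum_m\zeta_mT\zeta_m1_m .$$
On the support of the kernel of the first sum, $||x|-|y||\ge1$, so $\varrho\gtrsim\langle y\rangle$. That kernel is therefore $O(\varrho^{1-n})$, and (3) applies.

By bounded overlap, it remains to bound $\zeta_mT\zeta_m$ uniformly in $m$. For $m\le3$ it is a Calderón–Zygmund operator, by (2).

For $m\ge4$, change variables by $P(r\omega)=(r+m-4)\omega$, where $1<r<7$ and $|\omega|=1$. The Jacobian is $J(y)=((|y|+m-4)/|y|)^{n-1}\approx m^{n-1}$. So conjugation by $f\mapsto f\circ P$ changes operator norms by bounded factors.

The map $\Psi=m^{-1}\Phi\circ P$ has bounded first and second derivatives and satisfies $|\Psi(x)-\Psi(y)|\gtrsim|x-y|$, uniformly in $m$. Since $k$ is homogeneous of degree $1-n$, the new kernel is
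$$-i\,\zeta_4(x)\zeta_4(y)\,m^{-n}J(y)\,\big(\partial_{v_j}k+P_j(y)\partial_\tau k\big)(\Psi(x)-\Psi(y)).$$
By (2), it is $O(|x-y|^{-n})$ and its gradient is $O(|x-y|^{-n-1})$, uniformly in $m$. The operator is also uniformly bounded on $L^2$. The Calderón–Zygmund theorem gives the uniform $L^p$ bound.

Since $\langle D\rangle=\langle D\rangle^{-1}+\sum_jD_j\,D_j\langle D\rangle^{-1}$, Mikhlin's theorem now shows that $\mathcal B_h\,((1-\theta)w_\nu)(D)$ is bounded.

**Step 3: low frequencies.** We use the splitting of [CSWY] to prove, for Schwartz $f$ and $1<p<\infty$,
$$\|\mathcal B_hf\|_p\lesssim\sum_{|\alpha|\le n-2}\|\langle x\rangle^{|\alpha|+2-n}\partial^\alpha f\|_p. \tag{4}$$
Let $(\chi_j)_{j\ge0}$ be a smooth dyadic partition of unity, with $\chi_j$ supported in $2^{j-1}\le|x|\le2^{j+1}$ for $j\ge1$. Decompose $\mathcal B_h=\sum\chi_i\mathcal B_h\chi_j$.

By (2), the terms with $|i-j|\ge3$ have total kernel
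$$O\big((\langle x\rangle+\langle y\rangle)^{2-2n}\big)\le C(\langle x\rangle+\langle y\rangle)^{-n}\langle y\rangle^{2-n}.$$
The kernel $(\langle x\rangle+\langle y\rangle)^{-n}$ is bounded on $L^p$ by Schur's test with a power weight. The terms with $|i-j|\le2$ and $j\le7$ are covered by Step 1.

For the remaining terms, let $f,u\in C_c^\infty$ be supported where $|x|\approx R$ and $|x|\ge32$. For $z\in B_2$, put
$$f_z(\tau)=\tfrac12\tau^{n/2-1}\int_{S^{n-1}}f(z+\sqrt\tau\,\omega)\,d\omega ,$$
which is supported where $\tau\approx R^2$. Define $u_z$ in the same way. Since $(e^{itH_0}f)(z)=(-4\pi it)^{-n/2}\widehat{f_z}(1/4t)$,
$$\langle\mathcal B_hf,u\rangle=c_n\int h(z)\int_0^\infty s^{n-2}\widehat{f_z}(s)\overline{\widehat{u_z}(s)}\,ds\,dz .$$
By the $L^p$ bound for the Hilbert transform, the inner integral is at most $C\|\partial_\tau^{n-2}f_z\|_p\|u_z\|_{p'}$. Hölder's inequality on the sphere gives
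$$\|u_z\|_{p'}\lesssim R^{(n-2)/p}\|u\|_{p'},\qquad\|\partial_\tau^{n-2}f_z\|_p\lesssim R^{(n-2)/p'}\sum_{|\alpha|\le n-2}R^{|\alpha|-2(n-2)}\|\partial^\alpha f\|_p .$$
Multiplying these bounds and summing over the annuli in $\ell^p$ proves (4).

Finally apply (4) to $f_0=(\theta w_\nu)(D)f$. If $|\alpha|\ge\nu$, then $\|\partial^\alpha f_0\|_p\lesssim\|f\|_p$ by Mikhlin's theorem. If $r=\nu-|\alpha|>0$, then $\langle x\rangle^{|\alpha|+2-n}\le|x|^{-r}$ and $r<n/p$. Hardy's inequality then gives
$$\||x|^{-r}\partial^\alpha f_0\|_p\lesssim\||D|^r\partial^\alpha f_0\|_p\lesssim\|f\|_p.\qquad∎$$

## 4. Symbol estimates from symmetry

**Proposition 4.** Let $L$ be admissible. There is $a_L\in C^\infty(\mathbb R^n\times(\mathbb R^n\setminus0))$ such that
$$W_Lf(x)=(2\pi)^{-n}\int e^{ix\xi}a_L(x,\xi)\hat f(\xi)\,d\xi,\qquad f\in\mathcal D. \tag{5}$$
Moreover:

**(i)** For all $R,\lambda_0>0$, we have $|\partial_x^\alpha\partial_\xi^\beta a_L|\le C|\xi|^{-|\beta|}$ on $|x|\le R$, $|\xi|\ge\lambda_0$.

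**(ii)** If $L$ is small, then $\|W_L-1\|_{2\to2}\lesssim\|L\|_1$. For $|x|\le4$ and all $\xi\ne0$,
$$|\partial_x^\alpha\partial_\xi^\beta(a_L-1)|\le C\|L\|_N(1+\|L\|_N)^N|\xi|^{-|\beta|},$$
where $C$ and $N$ depend only on $\alpha,\beta,n,\delta$.

**(iii)** If $L$ is small and $\phi\in S^{\nu-n}$ with $0<\nu<n/2$, then $|\partial^\beta\widehat{W_L^*\phi}(\xi)|\le C_\beta|\xi|^{-\nu-|\beta|}$ for $0<|\xi|\le1$.

*Proof.* **Step 1: dependence on $L$ in $L^2$.** Let $I=(E_0,\infty)$ and $R_0^\pm=R_0(E\pm i0)$. The stationary formula [Ku], written with the factorization of Lemma 2, reads
$$\langle(W_L-1)1_I(H_0)f,u\rangle=-\frac1{2\pi i}\int_I\big\langle(1+\Lambda_LQ(E))^{-1}\Lambda_LZ(R_0^+-R_0^-)f,\ ZR_0^-u\big\rangle\,dE .$$
By the resolvent identity,
$$(1+\Lambda_LQ(E))^{-1}=1-\Lambda_LZ(H_0+L-E-i0)^{-1}Z^*.$$
By (K2), this is uniformly bounded on $I$ if $E_0>0$.

So for $L'$ near $L$ in $\|\cdot\|_1$, the Neumann series and (K2) expand $W_{L'}1_I(H_0)$ as a norm-convergent power series in $L'-L$. At $L=0$ we may take $E_0=0$. This gives the first assertion of (ii).

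**Step 2: from $L^2$ to $L^\infty$.** Let $P_\lambda$ be the Fourier projection onto $\lambda\mathcal A$, where $\mathcal A=\{\frac12<|\xi|<2\}$. For $\mu>0$, write $L=2D\cdot b+(q+i\operatorname{div}b)$. The kernel of $R_0(-\mu^2)L$ is then bounded by
$$C\|L\|_1e^{-\mu|x-y|/2}\big(|x-y|^{1-n}\langle y\rangle^{-1-\delta}+|x-y|^{2-n}\langle y\rangle^{-2-\delta}\big).$$
Consequently
$$\|R_0(-\mu^2)L\|_{r\to r}\lesssim\|L\|_1\min(1,\mu^{-1}),\qquad\tfrac{2n}{n-2}\le r\le\infty. \tag{6}$$
For $\mu\ge1$ this is Young's inequality. For $\mu\le1$, integrate directly when $r=\infty$, use the Hölder and Hardy–Littlewood–Sobolev inequalities when $r=2n/(n-2)$, and interpolate.

If $L$ is small, take $\mu=\lambda$. Otherwise assume $\lambda\ge\lambda_0$ and take $\mu=C_1\lambda$ with $C_1$ large. In both cases the norm in (6) is below $\frac12$, and $-\mu^2$ lies below the spectrum. By intertwining,
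$$W_LP_\lambda=\big[(1+R_0(-\mu^2)L)^{-1}\mu^2R_0(-\mu^2)\big]^n\,W_LP_\lambda\,(1+H_0/\mu^2)^nP_\lambda. \tag{7}$$
All intermediate vectors lie in $H^\infty\subset\bigcap_{r\ge2}L^r$, so the inverses can be computed by Neumann series in $L^r$.

Let $1/r_j=\max(\frac12-\frac jn,0)$. By Young's inequality, $\mu^2R_0(-\mu^2)$ maps $L^{r_{j-1}}$ to $L^{r_j}$ with norm $\lesssim\mu^{n/r_{j-1}-n/r_j}$. Thus (7) and Step 1 expand $\lambda^{-n/2}W_{L'}P_\lambda$ as a power series in $L'-L$ with values in the bounded operators $L^2\to L^\infty$. The bounds are uniform in $\lambda\ge\lambda_0$. For the expansion about $L=0$, they are uniform in $\lambda>0$.

The range of $W_LP_\lambda$ consists of continuous functions. So the Riesz representation theorem defines $a_L(x,\cdot)\in L^2_{\rm loc}(\mathbb R^n\setminus0)$ satisfying (5). The map $L'\mapsto a_{L'}(0,\lambda\,\cdot)\in L^2(\mathcal A)$ has power series expansions with the same uniformity, and $a_0=1$.

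**Step 3: covariance.** Let $g(x)=y+sOx$ with $s>0$ and $O\in SO(n)$. Put $U_gf=f\circ g$ and $L^g=s^2U_gLU_g^{-1}$. The coefficients of $L^g$ are $sO^Tb\circ g$ and $s^2q\circ g$.

Differentiating in $g$ applies the operators $\partial_j$ and $x_i\partial_j$, which preserve the symbol classes. Hence $g\mapsto L^g$ is smooth for the norm $\|\cdot\|_1$. Its derivatives of order $m$ are locally $O(\|L\|_{m+1})$.

Since $W_{L^g}=U_gW_LU_g^{-1}$,
$$a_{L^g}(0,\xi)=a_L(y,s^{-1}O\xi).$$
By Step 2, the map $(y,s,O)\mapsto a_L(y,\lambda s^{-1}O\,\cdot)\in L^2(\mathcal A)$ is therefore smooth, with locally bounded derivatives, uniformly in $\lambda\ge\lambda_0$.

Differentiate at $s=1$, $O=\mathrm{Id}$. This bounds in $L^2(\mathcal A)$ every iterated derivative of $a_L(y,\lambda\xi)$ along $\partial_y$, $\xi\cdot\nabla_\xi$ and $\xi_i\partial_{\xi_j}-\xi_j\partial_{\xi_i}$. These fields span all directions, because
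$$|\xi|^2\partial_{\xi_j}=\xi_j\,\xi\cdot\nabla_\xi+\sum_i\xi_i(\xi_i\partial_{\xi_j}-\xi_j\partial_{\xi_i}).$$
Sobolev embedding on $\mathcal A$ gives smoothness and (i).

If $\varepsilon_0$ is small enough, the expansion about $0$ applies to $L^g$ for all $|y|\le5$ and $\frac12\le s\le2$. Applying the same argument to $a_L-1$ gives (ii).

For (iii), take $y=0$ and write $P_\lambda U_gW_L^*\phi=(W_{L^g}P_\lambda)^*U_g\phi$. The operator $(W_{L^g}P_\lambda)^*$ and its $g$-derivatives have norm $O(1)$ on $L^2$, and norm $O(\lambda^{n/2})$ from $L^1$ to $L^2$. The function $U_g\phi$ and its $g$-derivatives are $O(\langle x\rangle^{\nu-n})$.

Split these functions at $|x|=1/\lambda$. Every $g$-derivative of $P_\lambda U_gW_L^*\phi$ then has $L^2$ norm $O(\lambda^{n/2-\nu})$. Take Fourier transforms and use Sobolev embedding as before. ∎

By intertwining, $\psi_\xi(x)=e^{ix\xi}a_L(x,\xi)$ solves $(H_0+L)\psi_\xi=|\xi|^2\psi_\xi$. By (5), $\widehat{W_L^*u}(\xi)=\langle u,\psi_\xi\rangle$ for compactly supported $u\in L^2$.

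## 5. Factorization over spatial scales

Let $L'$ be small and let $L''=L'+K$ be admissible, where the coefficients of $K$ lie in $C_c^\infty(B)$. Denote the associated objects by $H',W',a',\psi'$ and $H'',W'',a'',\psi''$. Put $F_\xi=K\psi''_\xi$.

For $f,u\in\mathcal D$, the quantity $\langle e^{itH''}W''f,e^{itH'}W'u\rangle$ tends to $\langle f,u\rangle$ as $t\to+\infty$. Integrating its derivative gives
$$\langle(W'^*W''-1)f,u\rangle=-i\int_0^\infty\langle KW''e^{itH_0}f,\,W'e^{itH_0}u\rangle\,dt. \tag{8}$$

**Proposition 5.** Let $0\le\nu\le n-2$, $1<p<n/\nu$ and $N_1=N_0+n+1$. Suppose that
$$|\partial_x^\alpha\partial_\xi^\beta(e^{-ix\xi}F_\xi(x))|\le M\,w_\nu(\xi)|\xi|^{-|\beta|}\qquad\text{for }|\alpha|,|\beta|\le N_1.$$
Then $\|W'^*W''-1\|_{p\to p}\le CM$. The constant $C$ depends on $L'$ only through a bound for finitely many of the norms $\|L'\|_N$.

*Proof.* Take a real $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B$. Expand in Fourier series on $[-\pi,\pi]^n$:
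$$e^{-ix\xi}F_\xi(x)=w_\nu(\xi)\sum_{l\in\mathbb Z^n}e^{ilx}r_l(\xi),\qquad\chi(x)a'(x,\xi)=\sum_{m\in\mathbb Z^n}e^{imx}s_m(\xi).$$
By the hypothesis and Proposition 4(ii), $r_l$ and $s_m$ are Mikhlin multipliers with norms $O(M\langle l\rangle^{-N_1})$ and $O(\langle m\rangle^{-N_1})$.

Insert these series in (8). Lemma 2 and (K2) justify exchanging the sums with the integral. We obtain
$$W'^*W''-1=-i\sum_{l,m}s_m(D)^*\,\mathcal B_{\chi e^{i(l-m)x}}\,w_\nu(D)\,r_l(D).$$
By Proposition 3, the general term has norm $O(M\langle l\rangle^{N_0-N_1}\langle m\rangle^{N_0-N_1})$ on $L^p$. This is summable. ∎

Now let $H=H_0+L$ be as in the Theorem. Let $L_j$ have coefficients $(1-\theta(2^{-j}x))(b,q)$, and put $W_j=W_{L_j}$.

**Proposition 6.** For all large $J$, $W_J$ is unitary and bounded on $L^p$ for every $1<p<\infty$.

*Proof.* Apply the dilation $g(x)=2^{j+1}x$. Conjugation by $U_g$ preserves operator norms on $L^p$. By (1),
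$$\|L_j^g\|_N+\|L_{j+1}^g\|_N\le C_N2^{-j\delta}.$$
The coefficients of $L_j^g-L_{j+1}^g$ lie in $C_c^\infty(B)$.

For large $j$, Proposition 4(ii) and Proposition 5 with $\nu=0$ therefore show that $W_j$ is unitary and
$$\|W_j-1\|_{2\to2}\lesssim2^{-j\delta},\qquad\|W_{j+1}^*W_j-1\|_{p\to p}\le C_p2^{-j\delta}.$$
Hence the operators $W_{m+1}^*W_J=(W_{m+1}^*W_m)\cdots(W_{J+1}^*W_J)$ are bounded on $L^p$ uniformly in $m$. They converge to $W_J$ on $L^2$, so Fatou's lemma finishes the proof. ∎

## 6. Zero energy

Fix a large $J$ and dilate by $2^J$. This changes neither $\kappa$ nor the norms of $W$. We now have $H=H'+K$, where $H'=H_0+L'$, $\|L'\|_N\le C_N2^{-J\delta}$, and $K$ has coefficients in $C_c^\infty(B)$.

Write $\tilde f=\widehat{W'^*f}$, $\lambda=|\xi|$ and $F_\xi=K\psi_\xi$. For a scalar or Banach-valued function of small $\xi\ne0$, the notation $f=O_*(w)$ means $\|\partial^\beta f\|\le C_\beta w\lambda^{-|\beta|}$ for all $\beta$. Put
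$$\gamma(\lambda)=\lambda\quad(n=3),\qquad\gamma(\lambda)=\lambda^2\log(1/\lambda)\quad(n=4),\qquad\gamma(\lambda)=\lambda^2\quad(n\ge5).$$
Let $\nu=\kappa$ if $\kappa>0$. If $\kappa=0$, let $\nu\in(0,1)$ be arbitrary.

**Proposition 7.** If $J$ is large, then $F_\xi=O_*(\lambda^{-\nu})$ in $C^N(B)$ for every $N$. If $c\not\equiv0$, there are finitely many $u_j\in C_c^\infty$ such that $\sum_j|\widehat{W^*u_j}(\xi)|\gtrsim1/\gamma(\lambda)$ for small $\xi\ne0$.

*Proof.* **Step 1: transforms of zero modes.** If $c\not\equiv0$, fix $\phi_*\in\mathcal N$ with $c(\phi_*)\ne0$ before dilating. The functions $(L-L_J)\phi_*$ are $O(\langle x\rangle^{-n-\delta})$ uniformly in $J$. Their integrals tend to $\int L\phi_*\ne0$.

So the dilation-invariant ratio $|\int K\phi_*|/\|K\phi_*\|_1$ stays away from zero as $J\to\infty$. Since $a'=1+O(2^{-J\delta})$ on $B$, we can fix $J$ so that
$$|\widetilde{K\phi_*}(\xi)|\gtrsim1\qquad\text{for small }\xi\neq0. \tag{9}$$

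Let $\mathcal N_2=\mathcal N\cap L^2$. By Lemma 1, $\mathcal N=\mathcal N_1\oplus\mathcal N_2$, where $\mathcal N_1=\mathbb C\phi_*$ if $n\le4$ and $c\not\equiv0$, and $\mathcal N_1=\{0\}$ otherwise.

For $f\in L^2(B)$, Proposition 4(ii) gives $\tilde f=O_*(\|f\|_2)$. For $\phi\in\mathcal N_2$ we have $K\phi=-H'\phi$, so $\widetilde{K\phi}=-|\xi|^2\tilde\phi$. Lemma 1 and Proposition 4(iii) give, for $\phi\in\mathcal N_2$,
$$\widetilde{K\phi}=O_*(\lambda^{2-\nu}),\qquad\text{and}\qquad\widetilde{K\phi}=O_*(\lambda)\ \text{ if }n\le4. \tag{10}$$
When $\nu=2$, the first bound is just $\widetilde{K\phi}=O_*(1)$.

**Step 2: the resolvent of $H'$.** Let $G(\lambda)=(H'-\lambda^2-i0)^{-1}:L^2(B)\to H^2(B_4)$. Let $G(0)$ be the restriction of the inverse of the isomorphism $H':\dot H^1\to\dot H^{-1}$. Put $\Gamma(\lambda)=G(\lambda)-G(0)$.

The spectral theorem and (5) give
$$\lambda^{-2}\Gamma(\lambda)f=(2\pi)^{-n}I[\psi'_\eta\tilde f(\eta)](\lambda)+(1-\theta(\sqrt{H'}))H'^{-1}(H'-\lambda^2)^{-1}f, \tag{11}$$
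where
$$I[m](\lambda)=\int\frac{\theta(\eta)m(\eta)\,d\eta}{|\eta|^2(|\eta|^2-\lambda^2-i0)}.$$
The last term of (11) is analytic in $\lambda^2$ near $0$. Pairing (11) with $f'\in L^2(B)$ replaces $\psi'_\eta\tilde f$ by $\tilde f\,\overline{\tilde{f'}}$.

If $m$ is smooth away from $0$ and $m=O_*(|\eta|^\rho)$ with $\rho\ge0$, then
$$I[m](\lambda)=\int_{|\eta|>\lambda}\theta m\,|\eta|^{-4}d\eta+O_*\big(\lambda^{\min(n-4+\rho,\,1)}\big). \tag{12}$$
To see this, put $\mu(r)=r^{n-4}\int_{S^{n-1}}(\theta m)(r\omega)\,d\omega$. The remainder equals
$$\int_0^\infty\mu(\lambda r)\Big[\frac r{r^2-1-i0}-\frac{1_{r>1}}r\Big]dr .$$
The bracket is $O(r)$ near $0$, is $O(r^{-3})$ at infinity, and is a distribution of order one near $1$. Applying $\lambda\partial_\lambda$ replaces $\mu$ by $r\mu'$. This proves (12).

We now claim the following, for $f\in L^2(B)$ with $\|f\|_2\le1$ and $\phi,\phi'\in\mathcal N_2$.

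- **(A)** $\Gamma(\lambda)=O_*(\gamma)$.
- **(B)** $\lambda^{-2}\langle\Gamma(\lambda)K\phi,K\phi'\rangle\to\langle\phi,\phi'\rangle$ as $\lambda\to0$.
- **(C)** If $\mathcal N_1\ne\{0\}$, then $|\langle\Gamma(\lambda)K\phi_*,K\phi_*\rangle|\gtrsim\gamma$ and $\langle\Gamma(\lambda)K\phi,K\phi_*\rangle=o(\gamma)$.
- **(D)** $\langle\Gamma(\lambda)f,K\phi\rangle=O_*(\lambda^2)$.

Claim (A) is (12) with $\rho=0$. In (B), the bounds (10) give $n-4+\rho\ge1$, so (B) follows from (12) and Plancherel's theorem.

The lower bound in (C) follows from (9). For $n=4$, use (12). For $n=3$, use that the imaginary part is a positive multiple of $\lambda\int_{S^2}|\widetilde{K\phi_*}(\lambda\omega)|^2d\omega$. By (10) and (12), the second expression in (C) is $O(\lambda^2\log(1/\lambda))$ for $n=3$ and $O(\lambda^2)$ for $n=4$.

For $n\ge4$, (D) follows from (10) and (12). For $n=3$ we must exclude a logarithm in
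$$(2\pi)^{-3}\int_{|\eta|>\lambda}\theta\,\tilde f\,\overline{\widetilde{K\phi}}\,|\eta|^{-4}d\eta .$$
Its $\lambda\partial_\lambda$ derivative is $O_*(1)$, so it suffices to show that it is bounded. Since $\tilde\phi=O(|\eta|^{-1})$ near $0$, it equals $-\langle f,(H'+\lambda^2)^{-1}\phi\rangle+O(1)$.

Put $v=d(\phi)\cdot x/(2\langle x\rangle)$. By Lemma 1, $\phi=-\Delta v+O(\langle x\rangle^{-2-\delta})$. We have $\|R_0(-\lambda^2)\Delta v\|_\infty\le2\|v\|_\infty$, and the Newton potential of $\langle x\rangle^{-2-\delta}$ is bounded. So $R_0(-\lambda^2)\phi$ is uniformly bounded in $L^\infty$. By (6) with $r=\infty$, so is $(H'+\lambda^2)^{-1}\phi$. This proves (D).

**Step 3: block inversion.** Take $L''=L$ in (8), multiply by the unitary $W'$, and evaluate the time integral as an Abel limit. This gives the Lippmann–Schwinger equation
$$\psi_\xi=\psi'_\xi-G(\lambda)F_\xi\qquad\text{on }B_4. \tag{13}$$
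Hence $M(\lambda)F_\xi=K\psi'_\xi$, where $M(\lambda)=1+KG(\lambda)=M(0)+K\Gamma(\lambda)$ acts on $L^2(B)$.

The operator $KG(0)$ is compact. A function $\phi\in\dot H^1$ lies in $\mathcal N$ exactly when $\phi=-H'^{-1}K\phi$. It follows that $K$ is injective on $\mathcal N$ and that $\ker M(0)=K\mathcal N$. In particular, $\dim\mathcal N<\infty$. It also follows that
$$\langle M(\lambda)f,\phi\rangle=\langle\Gamma(\lambda)f,K\phi\rangle,\qquad\phi\in\mathcal N. \tag{14}$$
By the Fredholm alternative, $M(0)$ is an isomorphism from $X=(K\mathcal N)^\perp$ onto $Y=(\mathcal N|_B)^\perp$.

Write $F_\xi=f_0+K\phi_1+K\phi_2$ with $f_0\in X$ and $\phi_i\in\mathcal N_i$. Split the equation $M(\lambda)F_\xi=K\psi'_\xi$ into three rows:

1. its orthogonal projection onto $Y$;
2. its pairing with $\mathcal N_1$, divided by $\gamma$;
3. its pairing with $\mathcal N_2$, divided by $\lambda^2$.

Omit rows and columns belonging to zero spaces. By (14) and (A)–(D), the resulting block matrix is $O_*(1)$ and has the form
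$$\begin{pmatrix}M(0)|_X&0&0\\ O(1)&e(\lambda)&0\\ O(1)&O(1)&\mathcal G\end{pmatrix}+o(1).$$
Here $|e(\lambda)|\gtrsim1$, and $\mathcal G$ is the Gram matrix of a basis of $\mathcal N_2$. So for small $\lambda$ the matrix has a uniformly bounded inverse, which is then $O_*(1)$.

By (10), the three right-hand sides are $O_*(1)$, $O_*(1/\gamma)$ and $O_*(\lambda^{-\nu})$. The second occurs only if $\mathcal N_1\ne\{0\}$, and then $1/\gamma\lesssim\lambda^{-\nu}$. Thus $F_\xi=O_*(\lambda^{-\nu})$ in $L^2(B)$.

By (13), $\psi_\xi=O_*(\lambda^{-\nu})$ in $L^2(B_4)$. Since $H^j\psi_\xi=|\xi|^{2j}\psi_\xi$ for all $j$, interior elliptic regularity gives the same bound in $C^N(B_2)$. This proves the first assertion.

**Step 4: the lower bound.** Suppose $c\not\equiv0$. By (14) and (9),
$$|\langle\Gamma(\lambda)F_\xi,K\phi_*\rangle|=|\langle\psi'_\xi,K\phi_*\rangle|\gtrsim1 .$$
So $\|F_\xi\|_2\gtrsim1/\gamma$ by (A).

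On the other hand, $M(0)f_0=K\psi'_\xi-K\Gamma(\lambda)F_\xi$ gives $\|f_0\|_2\lesssim1+\gamma\|F_\xi\|_2$. Hence the orthogonal projection of $F_\xi$ onto $K\mathcal N$ has norm $\gtrsim1/\gamma$.

Let $(\phi^j)$ be a basis of $\mathcal N$ and put $u_j=K^2\phi^j\in C_c^\infty$. Then $\widehat{W^*u_j}(\xi)=\langle K\phi^j,F_\xi\rangle$, which proves the second assertion. ∎

## 7. Proof of the Theorem

### Sufficiency in (a)

The case $p=2$ is clear. Let $1<p<n/\kappa$, and choose $\nu$ as in §6 with $p<n/\nu$. Note that $\nu\le n-2$.

The hypothesis of Proposition 5 holds for $H=H'+K$. For small $\xi$ this is Proposition 7, and for the remaining $\xi$ it is Proposition 4(i). So $W'^*W$ is bounded on $L^p$. By Proposition 6, so is $W=W'(W'^*W)$.

### Necessity in (a)

We always have $n/\kappa\ge2$. So suppose that $W$ is bounded on $L^p$ for some $2<p<\infty$. We must show that $p<n/\kappa$.

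*The case $c\not\equiv0$.* We use a stationary form of the local decay argument of [CSWY]. By duality, $W^*u_j\in L^{p'}$. By the Hausdorff–Young inequality, $\widehat{W^*u_j}\in L^p$. Proposition 7 then forces
$$\int_0^{1/2}\gamma(\lambda)^{-p}\lambda^{n-1}\,d\lambda<\infty .$$
This means $p<3$ if $n=3$, and $p<n/2$ if $n\ge5$. It is impossible if $n=4$.

*The case $c\equiv0$, $d\not\equiv0$.* The operator $H$ has finitely many negative eigenvalues, because $H'\ge\frac12H_0$ and $K:\dot H^1\to\dot H^{-1}$ is compact. Together with (K1) and $\dim\mathcal N<\infty$, this shows that $1-WW^*$ has finite rank.

Both $W$ and $W^*$ are bounded on $L^{p'}$, the first by sufficiency and the second by duality. The range of $1-WW^*$ equals the image of $C_c^\infty$, so it lies in $L^{p'}$. This range contains some $\phi\in\mathcal N$ with $d(\phi)\ne0$. Hence $(n-1)p'>n$, that is, $p<n$.

### Proof of (b)

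We first identify the high-energy limit of $a_L$. This is the familiar high-velocity limit (see Arians [Ar]), and we include the short proof. For $|\omega|=1$, put
$$\varphi(x,\omega)=\int_{-\infty}^0\omega\cdot A(x+t\omega)\,dt,\qquad\text{so that}\qquad\omega\cdot\nabla_x\varphi=\omega\cdot A.$$
Write $e^{-i\varphi}He^{i\varphi}=H_0+L_\omega$. Since $\omega\cdot(A-\nabla\varphi)=0$, the first-order operator $L_\omega$ commutes with $e^{i\lambda\omega\cdot x}$. Its coefficients are bounded. On $\{x\cdot\omega\le0\}$ they are $O(\langle x\rangle^{-1-\delta})$, and there $\varphi=O(\langle x\rangle^{-\delta})$.

Let $\hat u\in C_c^\infty$ and $u_\lambda=e^{i\lambda\omega\cdot x}u$. Then
$$e^{itH_0}u_\lambda=e^{i\lambda\omega\cdot x+it\lambda^2}(e^{itH_0}u)(x+2t\lambda\omega).$$
For large $\lambda$ and $t\ge0$, non-stationary phase gives $\|e^{itH_0}u\|_{H^1(|x|>\lambda t)}\lesssim\langle\lambda t\rangle^{-2}$. Therefore
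$$\|L_\omega e^{itH_0}u_\lambda\|_2\lesssim\langle\lambda t\rangle^{-1-\delta},\qquad\|(e^{i\varphi}-1)e^{itH_0}u_\lambda\|_2\to0\quad(t\to\infty).$$
Integrating the derivative of $e^{-itH}e^{i\varphi}e^{itH_0}u_\lambda$ gives $\|Wu_\lambda-e^{i\varphi}u_\lambda\|_2\lesssim1/\lambda$.

By Proposition 4(i), $Wu_\lambda=a_L(x,\lambda\omega)u_\lambda+O(1/\lambda)$ locally uniformly. The same estimates show that the functions $a_L(\cdot,\lambda\omega)$ are locally equicontinuous. Hence
$$a_L(x,\lambda\omega)\to e^{i\varphi(x,\omega)}\quad\text{as }\lambda\to\infty,\text{ locally uniformly in }x. \tag{15}$$

Now suppose that $W$ is bounded on $L^p$ with $p=1$ or $p=\infty$. Fix $x_0$ and put $m(\xi)=e^{i\varphi(x_0,\xi/|\xi|)}$. For $f\in\mathcal D$, (5) and (15) give
$$W[f(\lambda(\cdot-x_0))](x_0+x/\lambda)\to m(D)f(x)\qquad\text{for every }x.$$
By Fatou's lemma, $\|m(D)f\|_p\le C\|f\|_p$ on $\mathcal D$.

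Define $f_N\in\mathcal D$ by $\hat f_N(\xi)=\theta(\xi/N)-\theta(N\xi)$, so that $\|f_N\|_1\lesssim1$. We claim that $\|m(D)f_N\|_1\lesssim1$. For $p=1$ this is immediate. For $p=\infty$, apply the bound to $f_N*u$ with $u$ Schwartz and use duality.

A weak-$*$ limit of a subsequence of $m(D)f_N$ is a finite measure whose Fourier transform equals $m$ away from $0$. So $m$ extends continuously to $0$. Being homogeneous of degree zero, it is constant.

The function $\varphi(x_0,\cdot)$ is continuous on the connected sphere, so it is constant too. This holds for every $x_0$, so $\varphi$ does not depend on $\omega$. Then $\omega\cdot\nabla\varphi=\omega\cdot A$ for all $\omega$, which gives $A=\nabla\varphi$ and $dA\equiv0$. This proves (b). ∎
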